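\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fit}{Fit}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RCD}{\mathrm{RCD}}

\begin{document}

\title[Effective estimate of Jordan constants]{Effective estimate of Jordan constants of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the work of Prokhorov, Shramov and Birkar, any finite group of birational self-maps of an $n$-dimensional rationally connected variety has a normal abelian subgroup of index at most $J(n)$. Their proof gives no value for $J(n)$. We show that $J(n)\leq \exp(Cn^{30})$, where $C$ is an effectively computable absolute constant. In particular this bounds the Jordan constant of the Cremona group in every rank. We replace the boundedness of Fano varieties by Ricci curvature. The main tools are a monotone count of almost linear functions, and an entropy version of G. Xu's squeeze lemma for covering groups.
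\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In $1878$ Jordan proved that a finite subgroup of $\mathrm{GL}_n(\mathbb{C})$ has a normal abelian subgroup whose index is bounded in terms of $n$. The optimal bound is $(n+1)!$ for $n\geq 71$, by Collins \cite{Col}. The Cremona group $\mathrm{Cr}_n=\Bir(\mathbb{P}^n)$ is much larger than $\mathrm{GL}_n(\mathbb{C})$, and one can ask the same two things about it.

\begin{question}\label{q}
Does Jordan's theorem hold for $\mathrm{Cr}_n$? If so, how large is the index in terms of $n$?
\end{question}

All varieties are complex. For a finite group $G$, let $\mathfrak{j}(G)$ be the least index of a normal abelian subgroup. Let $J(n)$ be the supremum of $\mathfrak{j}(G)$ over all finite groups $G\subset\Bir(V)$ and all rationally connected varieties $V$ of dimension $n$.

In $2009$, Serre \cite{Ser} proved Jordan's theorem for $\mathrm{Cr}_2$ and asked about higher rank.

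In $2016$, Prokhorov and Shramov \cite{PS1} reduced the first half of Question \ref{q} to the boundedness of terminal Fano varieties, and Birkar \cite{Bir} proved that boundedness.

\begin{theorem}[Prokhorov, Shramov and Birkar]\label{thm PSB}
$J(n)$ is finite for every $n$.
\end{theorem}

In $2017$, Yasinsky \cite{Yas} showed that $J(2)=7200$, and Prokhorov and Shramov \cite{PS2} bounded $J(3)$ by $107495424$. Both papers rest on classification results in low dimension.

For special groups there are explicit results in all dimensions. Using a fixed point theorem of Haution \cite{Hau}, J. Xu \cite{JXu} proved in $2020$ that finite $p$-subgroups of $\Bir(V)$ are abelian of rank at most $n$ if $p>n+1$. In $2024$, Koll\'ar and Zhuang \cite{KZ} bounded the rank of abelian $p$-subgroups for every $p$.

For general groups the proof of Theorem \ref{thm PSB} passes through a bounded family of Fano varieties which is not explicitly known. We know of no earlier explicit upper bound for $J(n)$, or for the Jordan constant of $\mathrm{Cr}_n$, when $n\geq 4$. Our main result is such a bound.

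\begin{theorem}\label{thm main}
There is an effectively computable absolute constant $C$ with the following property. If $V$ is a rationally connected variety of dimension $n$, then any finite subgroup of $\Bir(V)$ has a normal abelian subgroup, generated by at most $n$ elements, of index at most $\exp(Cn^{30})$.
\end{theorem}

\begin{remark}
The symmetric group gives $J(n)\geq (n+1)!$ for $n\geq4$. So Theorem \ref{thm main} determines $\log\log J(n)$ up to a constant factor. The exponent $30$ is not meant to be sharp, and for $n\leq 3$ the results above are much better.

Our argument does not invoke the boundedness of Fano varieties. It uses the minimal model program and the recent theorem of Guo, Song and Sturm \cite{GSS} on singular K\"ahler metrics, but no constant comes from them. The classification of finite simple groups is used in the last section only.
\end{remark}

The theorem also makes effective the Jordan property of klt singularities \cite{BFMS}, and Reichstein's lower bound for the essential dimension \cite{Rei}.

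\begin{cor}\label{cor main}
\begin{enumerate}
\item If a finite group $G$ acts faithfully, with a fixed point, on an $n$-dimensional klt variety, then $\mathfrak{j}(G)\leq \exp(Cn^{30})$.
\item Any finite group $G$ satisfies $\mathrm{ed}_{\mathbb{C}}(G)\geq \big(C^{-1}\log \mathfrak{j}(G)\big)^{1/30}$.
\end{enumerate}
\end{cor}

Our starting point is G. Xu's quantitative proof \cite{GXu} of the theorem of Kapovitch and Wilking \cite{KW} on generators of fundamental groups. His idea is the following. Under $Rc\geq0$, the number of almost orthonormal linear functions grows as the scale shrinks, and it is at most the dimension. By his squeeze lemma, a covering group can acquire new generators only at the scales where this number changes. We use this idea for a finite abelian group acting on a Fano variety. Three ingredients are needed.

The \textbf{first} ingredient is a real-valued count of almost linear functions. In \cite{GXu} each new function costs a power of the error, which leads to a doubly exponential bound. We use instead the trace of the Fisher metric of the heat kernel. This metric is used by Ge \cite{Ge} in his work on Gromov's volume growth conjecture, and the underlying gradient estimates are as in \cite{BGL, Bam}. We do not claim its monotonicity as new. We show that on average it is close to a projection at most scales, with errors that are summable over all scales.

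The \textbf{second} ingredient is a squeeze lemma for entropy, together with an estimate saying that the short elements of an abelian group depend very little on the base point. This estimate plays the role of the rescaling theorem of \cite{KW}. Its proof uses a commutator formula of the kind found in \cite{AT, BS}. We also use the $L^2$ duality argument known from the concentration of information for log-concave measures \cite{FMW}.

The \textbf{third} ingredient is algebraic. A cone construction and a Koll\'ar component carry the estimate from Fano varieties to rationally connected ones. A Chern number argument in the spirit of \cite{Hau, KZ} controls $p$-groups.

In outline, the proof runs as follows. Let $A\subset \Bir(V)$ be finite abelian. We build a chain of subgroups of $A$ by adjoining one short element at a time. Each element has few conjugates under the normalizer of $A$, and the chain is short because the count of linear functions cannot drop by more than $2n$. Hence a bounded power of any normalizing element acts unipotently on $A$. Together with the estimate for $p$-groups, this bounds the index of the Fitting subgroup. A reduction of the Jordan property to special subgroups, also through the classification, appears in \cite{MT}.

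Throughout, $C$ and $c$ denote effectively computable positive absolute constants, which may change from line to line.

\section*{Part I. Ricci curvature controls normalizers of abelian groups}

\begin{definition}
An \textbf{almost smooth $\RCD(0,N)$ space} is a compact $\RCD(0,N)$ space $(X,d,m)$ with $m(X)=1$, which has a connected open subset $X^\circ$ of full measure with the following property. On $X^\circ$, the distance is locally that of a smooth $N$-dimensional Riemannian metric $g$, and $m$ is a constant multiple of the volume. Actions on $X$ are assumed to be faithful and isometric, and to preserve $X^\circ$ and $m$.

A group of automorphisms of a finite abelian group $A$ acts \textbf{unipotently} if it preserves a chain of subgroups from $1$ to $A$ and acts trivially on the successive quotients.
\end{definition}

In this part we prove the following theorem.

\begin{theorem}\label{thm Ricci}
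Let a finite group $G$ act on an almost smooth $\RCD(0,N)$ space, $N\geq2$, and let $A$ be a normal abelian subgroup. Then $G$ has a subgroup of index at most $\exp(CN^{24})$ which acts unipotently on $A$ by conjugation.
\end{theorem}

\section{Heat kernel and commutator estimates}

Integrals are taken with respect to $m$, and tensors are computed on $X^\circ$. Let $P_t=e^{t\Delta}$, with kernel $H_t(x,y)$. For $t>0$ the kernel is Lipschitz and bounded below by a positive constant \cite{JLZ}, and it is smooth on $X^\circ\times X^\circ$.

A \textbf{test function} is a Lipschitz function $\psi$ with $\Delta\psi\in W^{1,2}\cap L^\infty$. The functions $H_t(x,\cdot)$ and $\log H_t(x,\cdot)$ are test functions. We use the second order calculus for test functions from \cite{Sav, Gi2}.

For a probability measure, $\Ent f=\int f\log f-(\int f)\log\int f$. When $t$ is fixed, $\Var_x$, $\Cov_x$ and $\Ent_x$ refer to the measure $H_t(x,y)\,dy$.

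The following facts hold on any compact $\RCD(0,N)$ space. See \cite{BGL, Sav} for (H1), \cite{GM} for (H2), \cite{Li} for (H3), \cite{Gi1} for (H4), and \cite{Sav, Gi2} for (H5).
\begin{enumerate}
\item[(H1)] $\Var_x f\leq 2tP_t|\nabla f|^2(x)$. If $f>0$, then
\[
\frac{t|\nabla P_tf|^2}{P_tf}(x)\leq \Ent_xf\leq tP_t\Big(\frac{|\nabla f|^2}{f}\Big)(x).
\]
\item[(H2)] $|\nabla_y\log H_t|^2\leq\partial_t\log H_t+N/(2t)$.
\item[(H3)] $(P_tf(w))^{3/2}\leq P_t(f^{3/2})(z)\exp\big(3d(w,z)^2/4t\big)$ for $f\geq0$.
\item[(H4)] $\Delta d(z,\cdot)^2\leq 2N$. Comparison with the Euclidean solution then gives $\int e^{\lambda d(z,w)^2}H_t(z,w)\,dw\leq(1-4\lambda t)^{-N/2}$ for $0<4\lambda t<1$.
\item[(H5)] $\int|\nabla^2\psi|^2\leq\int(\Delta\psi)^2$ for test functions $\psi$. Positive solutions of the heat equation satisfy $\frac{d}{dt}\int|\nabla u|^2/u\leq-2\int u|\nabla^2\log u|^2$.
\end{enumerate}

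For a subgroup $B\subset A$, put
\[
H^B_t(x,y)=\frac1{|B|}\sum_{b\in B}H_t(x,by).
\]
This kernel is symmetric, is $B$-invariant in each variable, and represents $P_t$ on $B$-invariant functions.

\begin{lemma}\label{lem moments}
Let $K=H^B$, let $z\in X^\circ$, and let $e\in T_zX^\circ$ be a unit vector. With norms taken for the measure $K_t(z,y)\,dy$, the function $s_e=\partial_e\log K_t(z,\cdot)$ has mean zero and
\begin{equation}\label{eq score}
\|s_e\|_2^2\leq \frac1{2t},\qquad \|s_e\|_4^2\leq\frac Ct .
\end{equation}
Moreover, for $w\in X$,
\begin{equation}\label{eq ratio}
\int\frac{K_t(w,y)^3}{K_t(z,y)^2}\,dy\leq e^{3d(w,z)^2/2t}.
\end{equation}
For $B=1$ we also have $\|\partial_t\log H_t(z,\cdot)\|_4\leq C\sqrt N/t$.
\end{lemma}

\begin{proof}
Let $f>0$ be $B$-invariant with $P_tf(z)=1$. By (H1),
\[
\lambda\int s_efK_t(z,\cdot)-\Ent_zf\leq\lambda\sqrt{\Ent_zf/t}-\Ent_zf\leq\lambda^2/4t
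\]
for $\lambda>0$. Take $f$ proportional to $e^{\lambda s_e}$, and do the same with $-e$. This gives $\int e^{\lambda s_e}K_t(z,\cdot)\leq e^{\lambda^2/4t}$ for all real $\lambda$, and (\ref{eq score}) follows. The inequality (\ref{eq ratio}) is dual to (H3).

For the last claim we write
\[
\partial_tH_t(z,w)=-\int\big\langle\nabla_yH_{t/2}(z,y),\nabla_yH_{t/2}(y,w)\big\rangle\,dy .
\]
Jensen's inequality, and (\ref{eq score}) with pole $y$, give for $p=2,4$
\[
\|\partial_t\log H_t(z,\cdot)\|_p\leq Ct^{-1/2}\,\|\nabla_y\log H_{t/2}(z,\cdot)\|_p ,
\]
where each norm is taken for the corresponding kernel. Integrating (H2) shows that the right side is at most $C\sqrt N/t$ for $p=2$. Then (H2) gives $\|\nabla_y\log H_t\|_4^2\leq CN/t$ for every $t$, and the case $p=4$ follows.
\end{proof}

Let $\psi$ be a test function which is smooth on $X^\circ$. Define
\[
\mathcal D=\langle\nabla\psi(x),\nabla_x\rangle+\langle\nabla\psi(y),\nabla_y\rangle,\qquad
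\sigma_r(x,y)=\mathcal D\log H_r(x,y)+\Delta\psi(y).
\]
Then $\sigma_rH_r$ is the kernel of the commutator $f\mapsto\langle\nabla\psi,\nabla P_rf\rangle-P_r\langle\nabla\psi,\nabla f\rangle$. In particular $\int\sigma_rH_r\,dy=0$.

If $\psi$ is $A$-invariant, define $\sigma^B_r$ in the same way from $H^B_r$. Then $\sigma^B_rH^B_r$ is the average of $\sigma_rH_r$ over the $B$-orbit of $y$. Hence for each $x\in X^\circ$,
\begin{equation}\label{eq sigmaB}
\int\sigma^B_rH^B_r\,dy=0,\qquad\int(\sigma^B_r)^2H^B_r\,dy\leq\int\sigma_r^2H_r\,dy .
\end{equation}

\begin{lemma}\label{lem commutator}
Let $0<t\leq\tau$ and $T=24N\tau$. Choose $(w,x,y)$ with density $H_\tau(w,x)H_t(x,y)$. Suppose $\psi=\psi_w$ depends measurably on $w$, and
\[
|\nabla^2\psi_w|^2(z)\leq U(z)\,e^{d(w,z)^2/T}.
\]
Then $\E\big[\sigma_\tau(w,x)^2+\sigma_t(x,y)^2\big]\leq CN^3\int U$. In particular, if $\psi$ does not depend on $w$, then $\iint\sigma_t^2H_t\leq CN^3\int|\nabla^2\psi|^2$.
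\end{lemma}

\begin{proof}
\textbf{Step (1)}. Fix $\psi$, a point $x\in X^\circ$ and a test function $f$. Put $u=H_s(x,\cdot)$ and $v=P_{r-s}f$. Differentiate $\int u\langle\nabla\psi,\nabla v\rangle$ in $s\in(0,r)$ and integrate by parts. This gives
\[
\int\sigma_rH_rf\,dy=\int_0^r\!\!\int\Big[(2\nabla^2\psi-\Delta\psi\,g)(\nabla u,\nabla v)-\Delta\psi\;u\Delta v\Big]ds .
\]
For $s>r/2$ we substitute $-u\Delta v=\partial_s(uv)-v\Delta u$ and integrate the first term in $s$.

Let $z_s$ be the Brownian motion generated by $\Delta$, with $z_0=x$ and $z_r=y$. At $z=z_s$ put
\begin{align*}
\alpha_s&=\nabla_z\log H_s(x,z),&\dot\alpha_s&=\frac{\Delta_zH_s(x,z)}{H_s(x,z)},\\
\beta_s&=\nabla_z\log H_{r-s}(z,y),&\dot\beta_s&=\frac{\Delta_zH_{r-s}(z,y)}{H_{r-s}(z,y)} .
\end{align*}
The identity above says that $\sigma_r(x,y)$ is the conditional expectation, given $x$ and $y$, of
\begin{align}
&\int_0^r(2\nabla^2\psi-\Delta\psi\,g)(\alpha_s,\beta_s)\,ds-\int_0^{r/2}\Delta\psi\,\dot\beta_s\,ds-\int_{r/2}^r\Delta\psi\,\dot\alpha_s\,ds\label{eq path}\\
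&\qquad+\Delta\psi(z_r)-\Delta\psi(z_{r/2}).\nonumber
\end{align}
The absolute convergence needed for this is part of Step (2).

\textbf{Step (2)}. Regard $w,x,y$ as the positions of a stationary Brownian motion at times $0,\tau,\tau+t$. We apply (\ref{eq path}) to each of the two segments, so $r=\tau$ or $r=t$.

Condition on an intermediate position $z=z_s$, whose law is $m$. The past and the future are then independent Brownian motions starting from $z$, and $w$ is at most time $2\tau$ away. By (H4), $\E[e^{2d(w,z)^2/T}\mid z]\leq C$. The Cauchy--Schwarz inequality and Lemma \ref{lem moments}, with pole $z$, give
\[
\E\big[|\nabla^2\psi_w|^2|\alpha_s|^2|\beta_s|^2\big]\leq\frac{CN^2}{s(r-s)}\int U .
\]
Since $|\Delta\psi|\leq\sqrt N|\nabla^2\psi|$ and $\int_0^r(s(r-s))^{-1/2}ds=\pi$, the first term of (\ref{eq path}) has $L^2$ norm at most $CN^{3/2}(\int U)^{1/2}$.

In the next two terms $\dot\beta_s$ and $\dot\alpha_s$ have conditional $L^4$ norm at most $C\sqrt N/r$. So these terms have $L^2$ norm at most $CN(\int U)^{1/2}$. The last two terms have $L^2$ norm at most $C(N\int U)^{1/2}$.
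\end{proof}

\section{Counting almost linear functions}

\begin{definition}
For $B\subset A$ and $K=H^B$, the \textbf{Fisher metric} at $x\in X^\circ$ and its mean trace are
\[
\Theta^B_t(x)=2t\int\nabla_x\log K_t\otimes\nabla_x\log K_t\;K_t(x,y)\,dy,\qquad\theta_B(t)=\int\tr\Theta^B_t .
\]
\end{definition}

By (\ref{eq score}), $0\leq\Theta^B_t\leq1$ as a symmetric endomorphism. Hence $0\leq\theta_B\leq N$. On the product of $\mathbb R^k$ with a space of diameter much less than $\sqrt t$, the Fisher metric is nearly the projection onto $\mathbb R^k$. So $\theta_B(t)$ is a substitute for the number of almost orthonormal linear functions on $X/B$ at scale $\sqrt t$.

In this section $B$ is fixed, and we omit it from the notation.

\begin{lemma}\label{lem monotone}
Let $M_t(e,e)=4t^2\int|\nabla_ys_e|^2K_t(x,y)\,dy$, where $s_e=\partial_e\log K_t(x,\cdot)$. Then $t\partial_t\Theta_t=\Theta_t-M_t\leq0$. In particular $\theta$ is nonincreasing.
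\end{lemma}

\begin{proof}
Both $u=K_t(x,\cdot)$ and $v=\partial_eK_t(x,\cdot)$ solve the heat equation. Hence $\frac d{dt}\int v^2/u=-2\int u|\nabla(v/u)|^2$, which is the identity. The inequality is (H1) applied to $s_e$.
\end{proof}

\begin{prop}\label{prop projection}
The function $\varpi(t)=\int\tr(\Theta_t-\Theta_t^2)$ satisfies $\int_0^\infty\varpi(t)\frac{dt}t\leq10N$.
\end{prop}

\begin{proof}
\textbf{Step (1)}. Fix $t$, a point $x\in X^\circ$ and a unit vector $e$ at $x$. Put
\[
s=\partial_e\log K_t(x,\cdot),\qquad f=\partial_e\log K_{2t}(x,\cdot),\qquad\varphi=P_tf .
\]
On $B$-invariant functions consider the quadratic forms
\[
\mathcal E(u)=2tP_t|\nabla u|^2(x),\qquad\mathcal E'(u)=2tP_t\big[(1-\Theta_t)(\nabla u,\nabla u)\big](x),\qquad\delta=\mathcal E-\Var_x .
\]
We have $0\leq\mathcal E'\leq\mathcal E$, and $\delta\geq0$ by (H1).

For $y\in X^\circ$ and $\xi=2t\nabla\varphi(y)$, expand the inequality $\Var_y\big(f-\partial_\xi\log K_t(y,\cdot)\big)\geq0$. This gives
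\[
\Var_yf\geq2t|\nabla\varphi|^2(y)+2t(1-\Theta_t)(\nabla\varphi,\nabla\varphi)(y).
\]
The number $\Theta_{2t}(e,e)/4t$ equals $\partial_eP_{2t}f(x)=\Cov_x(s,\varphi)$. It also equals the variance of $f$ for $K_{2t}(x,\cdot)$, which is $\Var_x\varphi+P_t(\Var_{(\cdot)}f)(x)$. Therefore
\begin{align*}
\frac{\Theta_{2t}(e,e)}{4t}&\leq2\Cov_x(s,\varphi)-\Var_x\varphi-\mathcal E(\varphi)-\mathcal E'(\varphi)\\
&=\tfrac12\Var_xs-2\Var_x(\varphi-\tfrac s2)-\delta(\varphi)-\mathcal E'(\varphi).
\end{align*}
Put $\eta=(\Theta_t-\Theta_{2t})(e,e)/4t$. Since $\Var_xs=\Theta_t(e,e)/2t$, we obtain
\[
2\Var_x(\varphi-\tfrac s2)+\delta(\varphi)+\mathcal E'(\varphi)\leq\eta .
\]
It follows that
\begin{align}
\mathcal E'(s)&\leq8\mathcal E'(\varphi)+2\mathcal E(s-2\varphi)\label{eq Eprime}\\
&\leq8\mathcal E'(\varphi)+8\Var_x(\varphi-\tfrac s2)+16\delta(\varphi)+4\delta(s)\leq16\eta+4\delta(s).\nonumber
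\end{align}

\textbf{Step (2)}. Sum (\ref{eq Eprime}) over an orthonormal basis at $x$ and integrate in $x$. By the symmetry of $K_t$ and Lemma \ref{lem monotone}, the left side becomes
\[
\frac1{2t}\int\tr\big((1-\Theta_t)M_t\big)\geq\frac{\varpi(t)}{2t}.
\]
On the right side, $\delta(s)=(M_t-\Theta_t)(e,e)/2t$. Hence
\[
\varpi(t)\leq8\big(\theta(t)-\theta(2t)\big)-4t\theta'(t).
\]
Since $\theta$ is monotone with values in $[0,N]$, the integral against $dt/t$ is at most $(8\log2+4)N$.
\end{proof}

\begin{cor}\label{cor Hessian}
Put
\[
Z_t(z,y)=\nabla_z^2\log K_t(z,y)+\frac{\Theta_t(z)}{2t},\qquad\mathcal V_t(z)=\int|Z_t|^2K_t\,dy,\qquad v(t)=4t^2\int\mathcal V_t .
\]
Then $\int_0^\infty v(t)\frac{dt}t\leq11N$.
\end{cor}

\begin{proof}
Differentiating $\int K_t\,dy=1$ twice gives $\int Z_tK_t\,dy=0$. Hence, by (H5),
\[
-\Big(\frac\theta{2t}\Big)'\geq2\iint|\nabla_z^2\log K_t|^2K_t=\frac1{2t^2}\Big(v+\int\tr\Theta_t^2\Big).
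\]
That is, $v\leq\varpi-t\theta'$.
\end{proof}

\section{Squeeze lemma and induction on scales}

Let $B\subsetneq B'\subset A$ and $t>0$. For $a\in B'/B$ put
\[
q(x,y,a)=\frac{H^B_t(x,ay)}{[B':B]\,H^{B'}_t(x,y)} .
\]
For fixed $x$ and $y$, this is a probability distribution in $a$. Choose $(x,y)$ with density $H_t$, and then choose $a$ with law $q(x,y,\cdot)$.

Given $x$ and the orbit $B'y$, the orbits $By$ and $Bay$ are independent and have the same law. In particular, given $x$, the point $ay$ has law $H^B_t(x,\cdot)$ modulo $B$. We think of $a$ as a random short element at $x$. Define
\[
L(x,y)=-\log q(x,y,1),\qquad h_{B,B'}(t)=\E L=\E\sum_aq(x,y,a)\log\frac1{q(x,y,a)} .
\]

\begin{lemma}\label{lem entropy}
The function $h=h_{B,B'}$ is positive and nondecreasing, and it goes from $0$ at $t=0$ to $\log[B':B]$ at $t=\infty$. Moreover
\begin{equation}\label{eq hprime}
2th'=\theta_B-\theta_{B'}=2t\,\E|\nabla_yL|^2,\qquad h_{B,B''}=h_{B,B'}+h_{B',B''}.
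\end{equation}
\end{lemma}

\begin{proof}
We have
\[
h=\log[B':B]-\iint H^B_t\log H^B_t+\iint H^{B'}_t\log H^{B'}_t .
\]
This gives the additivity, the limit at $\infty$, and the first equality in (\ref{eq hprime}). The second equality follows by expanding the square and averaging the cross term over $B'$.

Almost every point $x$ has trivial stabilizer. As $t\to0$, both $y$ and $ay$ concentrate near $Bx$, so $a=1$ with probability tending to $1$. Hence $h\to0$.
\end{proof}

\begin{lemma}\label{lem growth}
We have $\Var L\leq CN^3\,th'(t)\leq CN^4$. Consequently there is $\Lambda=CN^3$ such that $th'(t)\geq h(t)/\Lambda$ whenever $h(t)\leq1/8$.
\end{lemma}

\begin{proof}
\textbf{Step (1)}. Let $u(x)=\int L(x,y)H_t(x,y)\,dy$. This function is Lipschitz, and it is $A$-invariant because $A$ is abelian. Solve $\Delta\psi=u-h$ with $\psi$ of mean zero. Then $\psi$ is an $A$-invariant test function, smooth on $X^\circ$.

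We have $\mathcal DL=\sigma^{B'}_t-\sigma^B_t$. Integration by parts in $y$ and (\ref{eq sigmaB}) give
\[
\langle\nabla\psi,\nabla u\rangle(x)=\int(\sigma_tL+\mathcal DL)H_t\,dy=\Cov_x(\sigma_t,L).
\]
By Lemma \ref{lem commutator} and (H5), $\E\sigma_t^2\leq CN^3\Var u$. Hence
\[
\Var u=-\int\langle\nabla\psi,\nabla u\rangle\leq\big(CN^3\Var u\big)^{1/2}\Big(\int\Var_xL\Big)^{1/2}.
\]
By (H1) and (\ref{eq hprime}), $\int\Var_xL\leq2th'\leq N$. Since $\Var L=\Var u+\int\Var_xL$, the first claim follows.

\textbf{Step (2)}. Let $(q_a)$ be a probability vector with largest entry $q_*$. Let $r$ be the sum of $q_a\log(1/q_a)$ over the other entries, which are at most $1/2$. Then
\[
q_*\log\frac1{q_*}\leq1-q_*\leq\frac r{\log2},\qquad\sum_aq_a\log^2q_a\geq r\log2 .
\]
So $\sum q_a\log^2q_a\geq\frac14\sum q_a\log(1/q_a)$. This gives $\E L^2\geq h/4$, and therefore $\Var L\geq h/8$ if $h\leq1/8$.
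\end{proof}

For $B\neq A$, let $t_B$ be the first time at which $h_{B,A}=1/8$. It is the scale at which $A$ begins to differ from $B$. The next lemma is our version of the squeeze lemma in \cite{GXu}: the count of linear functions on $X/A$ must drop near this scale.

\begin{lemma}[Squeeze Lemma]\label{lem squeeze}
For every subgroup $B\neq A$,
\[
\theta_A(e^{-2\Lambda}t_B)-\theta_A(t_B)\geq\frac1{8\Lambda}.
\]
\end{lemma}

\begin{proof}
By (\ref{eq hprime}) and Lemma \ref{lem growth}, $\theta_B(t_B)\geq\theta_A(t_B)+1/(4\Lambda)$. Both $\theta_B$ and $\theta_A$ are nonincreasing, so
\[
\frac18\geq\int_{e^{-2\Lambda}t_B}^{t_B}(\theta_B-\theta_A)\frac{dt}{2t}\geq\Lambda\Big(\theta_A(t_B)+\frac1{4\Lambda}-\theta_A(e^{-2\Lambda}t_B)\Big).\qedhere
\]
\end{proof}

We now show that the short element $a$ carries little information about the base point.

\begin{prop}\label{prop information}
Take $B'=A$, and let $\nu$ be the law of $a\in A/B$. For every $t>0$,
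\[
\sum_a\nu(a)\log\frac1{\nu(a)}\leq h_{B,A}(t)+CN^4 .
\]
\end{prop}

\begin{proof}
\textbf{Step (1)}. Put $\rho_a(x)=\int q(x,y,a)H_t(x,y)\,dy$. These functions are $A$-invariant, because $A$ is abelian. The chain rule for entropy gives
\begin{equation}\label{eq chain}
\sum_a\nu(a)\log\frac1{\nu(a)}=h_{B,A}(t)+\int\sum_a\Ent_xq(x,\cdot,a)\,dx+\sum_a\Ent_m\rho_a .
\end{equation}

The sum $\sum_a|\nabla_yq|^2/q$ is the variance, under $q$, of the gradient of $y\mapsto\log H^B_t(x,ay)$. So its expectation is at most $\theta_B/2t\leq N/2t$. The same holds for $\nabla_x$. By (H1), the middle term of (\ref{eq chain}) is at most $N/2$.

Put $\rho_a^\tau=P_\tau\rho_a$ and
\[
\mathcal F_\tau=\sum_a\frac{\nabla\rho^\tau_a\otimes\nabla\rho^\tau_a}{\rho^\tau_a},\qquad\Phi(\tau)=\int\tr\mathcal F_\tau .
\]
The last term of (\ref{eq chain}) equals $\int_0^\infty\Phi\,d\tau$. By the Cauchy--Schwarz inequality,
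\[
\Phi(0)\leq\E|\nabla_x\log H_t+\nabla_x\log q|^2\leq2N/t .
\]
By (H5), $\Phi$ is nonincreasing. Hence $\int_0^t\Phi\leq2N$.

From now on $\Theta,\theta,\varpi,Z,\mathcal V,v$ refer to the kernel $K=H^A$. Since $\rho_a$ is $A$-invariant and $\sum_a\rho_a=1$, the Cauchy--Schwarz inequality also gives
\begin{equation}\label{eq processing}
0\leq\mathcal F_\tau\leq\Theta_\tau/2\tau .
\end{equation}

\textbf{Step (2)}. Let $\tau\geq t$ and $T=24N\tau$. For $w\in X^\circ$ and a unit vector $e$ at $w$, define
\[
\psi(z)=\int\partial_eK_T(w,y)\,\log K_T(z,y)\,dy .
\]
This is an $A$-invariant test function, and $\nabla\psi(w)=\Theta_T(w)e/2T$. Since $\int\partial_eK_T(w,y)\,dy=0$, we have
\[
\nabla^2\psi(z)=\int\partial_eK_T(w,y)\,Z_T(z,y)\,dy .
\]
Apply the Cauchy--Schwarz inequality twice, and then (\ref{eq score}) and (\ref{eq ratio}). We get
\begin{equation}\label{eq Hesspsi}
|\nabla^2\psi|^2(z)\leq\mathcal V_T(z)\int\frac{(\partial_eK_T(w,y))^2}{K_T(z,y)}\,dy\leq\frac CT\,\mathcal V_T(z)\,e^{d(w,z)^2/T}.
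\end{equation}

Now write $\rho^\tau_a(w)=\iint p\,dx\,dy$, where $p=H_\tau(w,x)H_t(x,y)q(x,y,a)$. Differentiate along $\nabla\psi$ at $w$, and add the divergences of $p\nabla\psi$ in $x$ and in $y$, which integrate to zero. Since $\psi$ is $A$-invariant, we obtain
\[
\langle\nabla\psi,\nabla\rho^\tau_a\rangle(w)=\iint p\,\big[\sigma_\tau(w,x)+\sigma_t(x,y)+\sigma^B_t(x,ay)-\sigma^A_t(x,y)\big]\,dx\,dy .
\]
By the Cauchy--Schwarz inequality and (\ref{eq sigmaB}),
\[
\mathcal F_\tau(\nabla\psi,\nabla\psi)(w)\leq C\,\E\big[\sigma_\tau(w,x)^2+\sigma_t(x,y)^2\,\big|\,w\big].
\]
Sum over a measurable orthonormal frame $e$ and integrate in $w$. Lemma \ref{lem commutator} and (\ref{eq Hesspsi}) give
\begin{equation}\label{eq horizontal}
\int\tr(\Theta_T^2\mathcal F_\tau)\leq4T^2\cdot\frac{CN^4}T\int\mathcal V_T=CN^4\,\frac{v(T)}T .
\end{equation}

\textbf{Step (3)}. We have $1-\Theta_T^2\leq2(1-\Theta_T)$ and $\Theta_T\leq\Theta_\tau\leq1$. So (\ref{eq processing}) gives
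\[
\tr\big((1-\Theta_T^2)\mathcal F_\tau\big)\leq\frac1\tau\tr\big((1-\Theta_T)\Theta_\tau\big)\leq\frac1\tau\Big[\tr(\Theta_\tau-\Theta_\tau^2)+\tr(\Theta_\tau-\Theta_T)\Big].
\]
Together with (\ref{eq horizontal}), this shows that for $\tau\geq t$
\[
\tau\Phi(\tau)\leq CN^3v(24N\tau)+\varpi(\tau)+\theta(\tau)-\theta(24N\tau).
\]
Integrate against $d\tau/\tau$. By Corollary \ref{cor Hessian} and Proposition \ref{prop projection},
\[
\int_t^\infty\Phi\,d\tau\leq CN^4+10N+N\log(24N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Ricci}]
\textbf{Step (1)}. We construct subgroups $1=B_0\subsetneq B_1\subsetneq\dots\subsetneq B_\ell=A$ and $G=G_0\supset G_1\supset\dots\supset G_\ell$, such that $G_j$ normalizes $B_j$.

Suppose $B_j\neq A$. Put $t_j=t_{B_j}$, and let $\nu$ be the law of $a\in A/B_j$ at time $t_j$. This law is invariant under conjugation by $G_j$.

At time $t_j$ we have $\E L=1/8$, and $\E L^2\leq CN^4$ by Lemma \ref{lem growth}. By the Paley--Zygmund inequality, $L\geq1/16$ with probability at least $cN^{-4}$. Hence
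\[
1-\nu(1)=\E(1-e^{-L})\geq cN^{-4}.
\]
By Proposition \ref{prop information}, there is therefore an element $a_j\neq1$ of $A/B_j$ with
\[
\nu(a_j)\geq e^{-\Lambda'},\qquad\Lambda'=CN^8 .
\]
Let $B_{j+1}$ be generated by $B_j$ and $a_j$. Let $G_{j+1}$ be the stabilizer of $a_j$ in $G_j$. All points in the orbit of $a_j$ have the same mass, so $[G_j:G_{j+1}]\leq e^{\Lambda'}$.

The group $G_\ell$ acts trivially on every $B_{j+1}/B_j$, and its index is at most $e^{\ell\Lambda'}$. It remains to prove that $\ell\leq CN^{16}$.

\textbf{Step (2)}. Let $q'$ be the distribution associated with $B_j\subset B_{j+1}$, and $q$ the one associated with $B_j\subset A$. Then
\[
-\log q'(x,y,1)\geq1-q'(x,y,1)\geq q'(x,y,a_j)\geq q(x,y,a_j).
\]
So $h_{B_j,B_{j+1}}(t_j)\geq e^{-\Lambda'}$. Integrating the differential inequality of Lemma \ref{lem growth}, we get
\begin{equation}\label{eq progress}
h_{B_j,B_{j+1}}(e^{\Lambda\Lambda'}t_j)\geq1/8 .
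\end{equation}

By additivity, $t_0\leq t_1\leq\cdots$. Divide the indices into consecutive blocks, as follows. A block which starts at $i$ consists of all $j\geq i$ with $t_j\leq e^{2\Lambda}t_i$.

The intervals $[e^{-2\Lambda}t_i,t_i]$, for the starting indices $i$, are disjoint. By Lemma \ref{lem squeeze}, $\theta_A$ drops by at least $1/(8\Lambda)$ on each of them. So there are at most $8N\Lambda\leq CN^4$ blocks.

Consider a block with $k$ elements which starts at $i$. By (\ref{eq progress}) and (\ref{eq hprime}),
\[
\frac k8\leq h_{B_i,A}(e^{2\Lambda+\Lambda\Lambda'}t_i)\leq\frac18+\frac N2(2\Lambda+\Lambda\Lambda').
\]
Hence $k\leq CN^{12}$, and $\ell\leq CN^{16}$.
\end{proof}

\section*{Part II. Abelian groups and $p$-groups on rationally connected varieties}

In this part we prove two estimates. Together they contain all the geometry needed for Theorem \ref{thm main}.

\begin{theorem}\label{thm two}
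Let $V$ be rationally connected of dimension $n\geq1$, and let $G\subset\Bir(V)$ be finite.
\begin{enumerate}
\item[(a)] If $A\subset G$ is abelian and $\gamma\in G$ normalizes $A$, then $\gamma^k$ acts unipotently on $A$ for some $k$ with $1\leq k\leq W:=\exp(Cn^{25})$.
\item[(b)] Any $p$-subgroup of $G$ has an abelian subgroup, generated by at most $n$ elements, of index at most $Q:=(4^n(n+1)!)^{2n}$. If $p>n+1$, the index can be taken to be $1$.
\end{enumerate}
\end{theorem}

The last sentence of (b) is J. Xu's theorem \cite{JXu}.

We use the following standard facts. A finite group of birational maps acts regularly on a smooth projective model. A smooth projective rationally connected variety has $H^i(\mathcal O)=0$ for $i>0$. By the holomorphic Lefschetz formula, any automorphism of finite order of such a variety has a fixed point. A variety is of \textbf{Fano type} if it is projective and carries a klt pair with ample anti-log-canonical divisor. Such varieties are rationally connected \cite{Zh}.

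\section{From Fano varieties to rationally connected varieties}

The link with Part I is the next theorem. Its first assertion is due to Eyssidieux, Guedj and Zeriahi \cite{EGZ}. Its second assertion is a special case of \cite[Theorem 1.1]{GSS}.

\begin{theorem}[\cite{EGZ}, \cite{GSS}]\label{thm GSS}
Let $V$ be a projective klt variety of dimension $n$ with $-K_V$ ample. Let $\alpha\in c_1(V)$ be a Fubini--Study form from a pluri-anticanonical embedding. There is a unique K\"ahler current $\omega\in c_1(V)$ with bounded potentials and $\mathrm{Ric}(\omega)=\alpha$, and it is a smooth K\"ahler metric on $V_{\rm reg}$. The metric completion of $(V_{\rm reg},\omega)$, with its volume measure, is a compact $\RCD(0,2n)$ space.
\end{theorem}

\begin{cor}\label{cor Fano}
Let a finite group $G$ act faithfully on an $n$-dimensional variety $E$ of Fano type, and let $A$ be a normal abelian subgroup. Then a subgroup of $G$ of index at most $W_0(n):=\exp(Cn^{24})$ acts unipotently on $A$.
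\end{cor}

\begin{proof}
The divisor $-K_E$ is big and its section ring is finitely generated. The anticanonical model $V$ is a klt Fano variety, and $E\dashrightarrow V$ is an equivariant birational contraction \cite{BCHM, PSh}.

Choose $\alpha$ to be $G$-invariant. By uniqueness, $\omega$ is $G$-invariant too. So $G$ acts on the completion of $(V_{\rm reg},\omega)$, which is an almost smooth $\RCD(0,2n)$ space once the measure is normalized. Now apply Theorem \ref{thm Ricci}.
\end{proof}

The following lemma is well known; see \cite{CXu, LX}.

\begin{lemma}\label{lem Kollar}
Let a finite group $G$ act faithfully on a klt variety $\mathcal C$ of dimension at least $2$, fixing a point $o$. There is a $G$-invariant prime divisor $E$ of Fano type on an equivariant birational model of $\mathcal C$. The kernel of the action of $G$ on $E$ is central in $G$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal C$ is affine. The quotient $\mathcal C/G$, with its branch divisor, is a klt pair. By \cite[Lemma 1]{CXu} it has a Koll\'ar component over the image of $o$. That is, there is a projective birational morphism with a single exceptional divisor, which lies over this point, is relatively anti-ample, and forms a plt pair with the boundary.

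Take the normalized pull-back to $\mathcal C$. The resulting pair is plt, and its exceptional locus $E$ is connected. Hence $E$ is irreducible and $G$-invariant. By adjunction it is of Fano type.

The kernel acts faithfully, by a character, on the normal line at the generic point of $E$. Conjugation by $G$ preserves this character, so the kernel is central.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm two}(a)]
We show by induction on $n$ that one can take $k\leq W_0(n)^n$. The case $n=0$ is trivial.

\textbf{Step (1)}. We may assume that $G=A\langle\gamma\rangle$. By the equivariant minimal model program \cite{BCHM, Pro}, we may also assume that $V$ is projective and terminal, with an equivariant contraction $f:V\to Y$ such that $\dim Y<n$ and $-K_V$ is $f$-ample. The base $Y$ is rationally connected.

Let $A_0\subset A$ be the kernel of the action on $Y$. By induction, $\gamma^{k_1}$ acts unipotently on $A/A_0$ for some $k_1\leq W_0(n)^{n-1}$.

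The element $\gamma$ has a fixed point on an equivariant resolution of $Y$. So it fixes a point $y\in Y$, and the whole group $G'=A_0\langle\gamma\rangle$ fixes $y$.

\textbf{Step (2)}. Choose $r\geq1$ such that $\mathcal L=-rK_V$ is Cartier, and form the relative cone
\[
\mathcal C=\operatorname{Spec}_Y\bigoplus_{j\geq0}f_*\mathcal L^j .
\]
It has dimension $n+1$. The group $G'$ acts faithfully on $\mathcal C$ and fixes the vertex over $y$.

Let $\mathcal T$ be the total space of $\mathcal L^{-1}$, with zero section $V_0$. The birational map $\mathcal T\to\mathcal C$ contracts $V_0$ to $Y$. The pair $(\mathcal T,(1-\frac1r)V_0)$ is klt, and $K_{\mathcal T}+(1-\frac1r)V_0\sim_{\mathbb Q}0$. Hence $\mathcal C$ is klt.

By Lemma \ref{lem Kollar}, $G'$ acts on an $n$-dimensional variety of Fano type, with a central kernel $I$. By Corollary \ref{cor Fano}, $\gamma^{k_2}$ acts unipotently on $A_0/(A_0\cap I)$ for some $k_2\leq W_0(n)$. It acts trivially on $A_0\cap I$. Hence $\gamma^{k_1k_2}$ acts unipotently on $A$.
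\end{proof}

\section{Fixed points of $p$-groups}

For a nonzero integer $j$, let $j_p$ be the largest power of $p$ dividing $j$. Put $0_p=\infty$.

\begin{proof}[Proof of Theorem \ref{thm two}(b)]
Let the $p$-group $P$ act faithfully on a smooth projective model $V$.

\textbf{Step (1)}. We have $\chi(\mathcal O_V)=1$. The denominator of the $n$-th Todd polynomial has $p$-part $p^{\lfloor n/(p-1)\rfloor}$ \cite{Hir}. So some Chern number of $V$ has $p$-part at most $p^{\lfloor n/(p-1)\rfloor}$.

By Hilbert's Theorem 90, the rational vector fields on $V$ have a $P$-invariant basis over $\mathbb C(V)$. This basis gives an equivariant rational section of the bundle of full flags in $T_V$. Let $S$ be the closure of the section. It is birational to $V$, and the pull-back of $T_V$ to $S$ has a filtration whose quotients are equivariant line bundles.

Hence some product of $n$ equivariant line bundles on $S$ has degree with $p$-part at most $p^{\lfloor n/(p-1)\rfloor}$. By polarization, $n!$ times this degree is a signed sum of top self-intersection numbers of equivariant line bundles. So there is an equivariant line bundle $\mathcal L$ with
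\[
(\mathcal L^n\cdot S)_p\leq p^{\lfloor n/(p-1)\rfloor}(n!)_p\leq p^{2n/(p-1)}\leq4^n .
\]
This $p$-part is $1$ if $p>n+1$. We twist $\mathcal L$ by an ample equivariant line bundle raised to a high power of $p$. Then $\mathcal L$ becomes ample, and the $p$-part is unchanged.

\textbf{Step (2)}. Let $S'\subset S$ be irreducible of dimension $e\geq1$ and invariant under a subgroup $P'$. Put $b=(\mathcal L^e\cdot S')_p$.

Let $k_0$ be a large power of $p$. The $e$-th difference of the Hilbert polynomial of $S'$ is $\mathcal L^e\cdot S'$. So there is $k\in\{k_0+1,\dots,k_0+e+1\}$ with $h^0(S',\mathcal L^k)_p\leq b$. Note that $k_p\leq e+1$, and that $k_p=1$ if $p>n+1$.

Irreducible representations of a $p$-group have $p$-power dimension, and they are induced from characters. Hence $H^0(S',\mathcal L^k)$ has an irreducible summand of dimension at most $b$. So a subgroup of $P'$ of index at most $b$ has a nonzero semi-invariant section of $\mathcal L^k$.

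The divisor of this section has $\mathcal L$-degree $k\,(\mathcal L^e\cdot S')$. Decompose the divisor into orbits of irreducible components. For some component $S''$, both the size of its orbit and $(\mathcal L^{e-1}\cdot S'')_p$ are at most $k_pb$. Thus $S''$ has dimension $e-1$ and is invariant under a subgroup of $P'$ of index at most $k_pb^2$.

\textbf{Step (3)}. Start from $S'=S$ and apply Step (2) $n$ times. Throughout, $k_pb\leq4^n(n+1)!$. If $p>n+1$, then $k_pb=1$ throughout. We obtain a subgroup of the required index which fixes a point of $S$.

This subgroup fixes a point $x\in V$ and a full flag in $T_xV$, and it acts faithfully on $T_xV$. Being finite, it is diagonalizable. So it is abelian and generated by at most $n$ elements.
\end{proof}

\section*{Part III. Finite groups of birational maps}

\section{The index of the Fitting subgroup}

In this section $G\subset\Bir(V)$ is finite and $n=\dim V\geq2$. The case $n=1$ of Theorem \ref{thm main} is classical. A \textbf{section} of $G$ is a quotient of a subgroup.

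Theorem \ref{thm two}(b) passes to sections, and it has the following consequences.
\begin{enumerate}
\item[(G1)] An elementary abelian $p$-section has order at most $Qp^n$.
\item[(G2)] A nilpotent section is generated by at most $R:=n+\log_2Q\leq Cn^2\log n$ elements.
\item[(G3)] A nilpotent section has an abelian subgroup, generated by at most $n$ elements, of index at most $Q^n$.
\end{enumerate}
For (G3), note that there are at most $n$ primes $p\leq n+1$.

We use these consequences of the classification \cite{GLS}. Every finite simple group is generated by two elements. A simple group $\Sigma$ of Lie type in characteristic $p$ has an elementary abelian $p$-subgroup of order at least $|\Sigma|^c$. Its Sylow $p$-subgroups are abelian only if $\Sigma\cong\mathrm{PSL}_2(p^f)$.

\begin{lemma}\label{lem simple}
Any nonabelian simple section $\Sigma$ of $G$ has $\log|\Sigma|\leq Cn^{25}$.
\end{lemma}

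\begin{proof}
The sporadic groups and the Tits group have bounded order. The alternating group of degree $j$ contains $(\mathbb Z/2)^{2\lfloor j/4\rfloor}$, so $j\leq CR$. For groups of Lie type in characteristic $p\leq n+1$, use (G1).

Suppose $\Sigma$ is of Lie type in characteristic $p>n+1$. Its Sylow $p$-subgroups are abelian, so $\Sigma\cong\mathrm{PSL}_2(p^f)$. Write $\Sigma$ as a quotient of $G'\subset G$. Let $P$ be a Sylow $p$-subgroup of $G'$, which is abelian, and let $\bar P$ be its image in $\Sigma$.

By the Frattini argument, $N_{G'}(P)$ maps onto $N_\Sigma(\bar P)$. So some $\gamma\in N_{G'}(P)$ acts on $\bar P$ with order $(p^f-1)/2$, which is prime to $p$. A unipotent automorphism of a $p$-group has $p$-power order. Hence Theorem \ref{thm two}(a) gives $(p^f-1)/2\leq W$.
\end{proof}

Let $F=\Fit(G)$ be the Fitting subgroup, and put $\bar G=G/F$.

\begin{lemma}\label{lem Fitting}
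$\log|\Fit(\bar G)|\leq Cn^{26}$.
\end{lemma}

\begin{proof}
Let $F_2\subset G$ be the preimage of $\Fit(\bar G)$. It is solvable, with Fitting subgroup $F$. By Gasch\"utz's theorem \cite[Chapter III, \S4]{Hup}, an element of $F_2$ which acts trivially on the Frattini quotient of $F$ lies in $F$.

Let $\gamma\in F_2$, and let $F_{(p)}$ denote the Sylow $p$-subgroup of $F$. The group $A=\prod_{p>n+1}F_{(p)}$ is abelian. So $\gamma^k$ acts unipotently on $A$ for some $k\leq W$.

For $p>n+1$, the element $\gamma^k$ then acts on $F_{(p)}$ as its $p$-part does. This $p$-part lies in an abelian Sylow subgroup of $G$ which contains $F_{(p)}$. Hence $\gamma^k$ centralizes $A$.

For $p\leq n+1$, the Frattini quotient of $F_{(p)}$ has order at most $Qp^n$, by (G1). Any automorphism of this vector space has order at most $Qp^n$ as well.

So every element of $F_2/F$ has order at most $W_1=W\cdot(Q(n+1)^n)^n$. By (G3), $|F_2/F|\leq Q^nW_1^n$.
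\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $F^*$ be the generalized Fitting subgroup of $\bar G$ \cite[Chapter 9]{Isa}. It is the product of $\Fit(\bar G)$ and of $r$ commuting quasisimple groups, whose centers lie in $\Fit(\bar G)$.

The quotient $F^*/\Fit(\bar G)$ is a product of $r$ nonabelian simple groups. It contains $(\mathbb Z/2)^r$, so $r\leq R$ by (G2). Lemmas \ref{lem simple} and \ref{lem Fitting} give
\[
\log|F^*|\leq Cn^{26}+CRn^{25}\leq Cn^{27}\log n .
\]
The group $F^*$ is generated by $R+2r\leq3R$ elements, and it contains its centralizer in $\bar G$. Hence $|\bar G|\leq|F^*|^{3R+1}$, and
\[
\log[G:F]\leq Cn^{29}\log^2n\leq Cn^{30}.
\]

By (G3) and the theorem of Chermak and Delgado \cite[Theorem 1.41]{Isa}, $F$ has a characteristic abelian subgroup $A$ of index at most $Q^{2n}$. By (G3) again, $A$ has a subgroup of index $i\leq Q^n$ which is generated by at most $n$ elements.

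Consider the subgroup $A^i$ of $i$-th powers. It is contained in this subgroup, so it is generated by at most $n$ elements. It is characteristic in $F$, hence normal in $G$. By (G2), $[A:A^i]\leq i^R$. Therefore
\[
\log[G:A^i]\leq Cn^{30}+(2n+nR)\log Q\leq Cn^{30}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
(1) For $n=1$ the group is cyclic. For $n\geq2$, take $E$ as in Lemma \ref{lem Kollar}. The group $G$ acts faithfully on the total space of the normal line bundle of $E$, over a dense invariant open subset of $E$. This total space is birational to $E\times\mathbb P^1$, which is rationally connected of dimension $n$. Now apply Theorem \ref{thm main}.

(2) A finite group of essential dimension $n$ acts faithfully on a unirational variety of dimension $n$. Such a variety is rationally connected, so Theorem \ref{thm main} applies.
\end{proof}

\end{document}
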